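\documentclass[a4paper,10pt]{article}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ann}{\mathfrak{a}}
\newcommand{\hull}[1]{\langle #1\rangle}
\DeclareMathOperator{\lc}{lc}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Small read-once width in some affine frame implies\\ quasi-polynomial identity testing by templated inputs}
\author{Claude}
\date{Autonomous unpublished manuscript}

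\begin{document}
\maketitle

\begin{abstract}
We construct explicit hitting sets of quasi-polynomial size for the affine orbits of read-once oblivious algebraic branching programs of polynomial width and degree, over any field. This answers questions of Saha and Thankey, including the one on the orbit of iterated matrix multiplication. Earlier constructions were exponential in the width. Our test points are sums of polylogarithmically many rescaled samples of a single curve, which we call a template, as in control theory. We prove that every curve with linearly independent coordinates is suitable. Since a linear change of frame preserves this condition, the frame does not need to be known.
\end{abstract}

\section{Introduction}

Deciding whether a polynomial is zero from its values at a few prescribed points is a basic problem of derandomization. A \emph{hitting set} for a class of polynomials is a set of points on which no nonzero member of the class vanishes identically. Small hitting sets exist for small circuits \cite{HS80}, and the difficulty is to write one down. A central class for which this has been done is that of read-once oblivious algebraic branching programs (ROABPs). These compute an entry of a product of $w\times w$ matrices, each depending on its own variable. The integer $w$ is called the width.

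The known constructions differ in what they assume about the coordinates read by the program. Forbes and Shpilka \cite{FS13} treated the following case:
\begin{description}
\item[c1)] The program reads the coordinates of the input, in a known order.
\end{description}
For $n$ variables and individual degree $d$, their hitting set has size $(ndw)^{O(\log n)}$. After a first result of Forbes, Saptharishi and Shpilka \cite{FSS14}, the same size was reached by Agrawal, Gurjar, Korwar and Saxena \cite{AGKS15} under a weaker hypothesis:
\begin{description}
\item[c2)] The program reads the coordinates of the input, in an unknown order.
\end{description}
Refinements can be found in \cite{GKS17,GG20}. Medini and Shpilka \cite{MS21}, and Saha and Thankey \cite{ST21}, then began the study of hitting sets for \emph{orbits} of circuit classes under the affine group. For ROABPs, the hypothesis becomes:
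\begin{description}
\item[c3)] The program reads unknown affine forms of the input, with independent linear parts.
\end{description}
Clearly $c1)\Rightarrow c2)\Rightarrow c3)$. If independence is dropped from $c3)$, one obtains all algebraic branching programs. Every branching program is therefore a limit of programs satisfying $c3)$, after a polynomial increase in size and in the number of variables.

Under $c3)$, Saha and Thankey obtained size $(nw)^{O(w^6\log n)}$ for multilinear programs. They asked for hitting sets that tolerate a large individual degree, for the orbits of general ROABPs, and in particular for the orbit of iterated matrix multiplication. To our knowledge, the best bound so far is that of Bhargava and Ghosh \cite{BG22},
\[
(ndw)^{O\left(w^2\log n\,\cdot\,\min\{w^2,\;d\log w\}\right)},
\]
valid in characteristic zero or larger than $d$. It is quasi-polynomial only when the width is polylogarithmic. More recently, derivations have given hitting sets for polynomials with few partial derivatives, and matrix hitting points for noncommutative programs \cite{BLMSSS26,Lu26}. These do not apply here: the monomial $x_1\cdots x_n$ has width one and $2^n$ independent derivatives, and we may only evaluate at scalars.

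In this paper we obtain a quasi-polynomial bound under $c3)$, for polynomial width and degree and in every characteristic. Our terminology comes from an analogy with output feedback stabilization. Building on the universal inputs of Sussmann \cite{Sus79}, Andrieu, Brivadis, Gauthier, Sacchelli and Serres \cite{ABGSS24} introduced \emph{control templates}. A template is one input shape that is replayed on successive periods with a new amplitude, and that remains informative after every rescaling and isometry. Problem $c3)$ calls for the same kind of object, with the linear group in place of the orthogonal group. We add up rescaled samples of one curve, and prove a universality theorem under a hypothesis on the curve that the whole linear group preserves. The codimension count of \cite{ABGSS24} gives no effective bound, so the proof has to be different, and no theorem of that paper is used.

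Several ingredients are borrowed. Sums of rescaled copies of a curve are the generators of Shpilka and Volkovich \cite{SV15}, and they were applied to orbits in \cite{MS21,ST21,BG22}. The plan of alternately merging two blocks of variables and simplifying the result by a shift is that of rank concentration \cite{ASS13,FSS14}. The quantity that we track is a form of the dimension of partial derivatives \cite{NW97}. The new step is a reduction theorem for this quantity (Theorem~\ref{th:red}), which refers to no coordinate system. Its proof exchanges the roles of generic samples, in the spirit of Green's hyperplane restriction theorem \cite{Gre89}.

\subsubsection*{Notations}

Throughout, $\F$ is an arbitrary field, logarithms are in base $2$, and $[n]=\{1,\dots,n\}$. Let $K$ be an infinite extension of $\F$ and $x=(x_1,\dots,x_n)$. For $S\subset[n]$, $K[x_S]$ is the ring of polynomials in the variables indexed by $S$. The product of two vector spaces, of polynomials or of operators, is the span of the products of their elements. For $a\in K^n$, the translation $\tau_a$ is given by $(\tau_ag)(x)=g(x+a)$. The \emph{hull} $\hull V$ of a subspace $V\subset K[x]$ is the span of all translates of its elements.

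The \emph{support} of a monomial is the set of variables occurring in it. Given an ideal $\II$ of a polynomial ring, a monomial is \emph{standard} if it is not the lexicographic leading monomial of an element of $\II$. Divisors of standard monomials are standard, and the standard monomials form a basis of the quotient by $\II$ \cite[Chapter 5, \S3]{CLO15}.

\section{Templated identity testing}

\subsection{Problem statement and main assumptions}

Consider a polynomial of the form
\begin{equation}\label{eq:F}
F(u)=f(Au+b),\qquad u=(u_1,\dots,u_N),
\end{equation}
where $f\in\F[x_1,\dots,x_n]$, $A\in\F^{n\times N}$ and $b\in\F^n$. We only know $N$ and an integer $s\ge2$ bounding the size of $f$. We want a short list of points, one of which is not a zero of $F$. We make two assumptions.

\begin{assumption}\label{ass:roabp}
We have $1\le n\le s$, and $f$ is nonzero of total degree at most $s$. Moreover,
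\begin{equation}\label{eq:roabp}
f=\alpha^\top B_1(x_1)B_2(x_2)\cdots B_n(x_n)\,\beta
\end{equation}
for some $w\le s$, some $\alpha,\beta\in\F^w$ and some matrices $B_i\in\F[x_i]^{w\times w}$.
\end{assumption}

\begin{assumption}\label{ass:rank}
The matrix $A$ has rank $n$.
\end{assumption}

The case $N=n$ is the orbit of $f$. Fixing the order of the variables in \eqref{eq:roabp} is no restriction, since a permutation can be absorbed in $A$.

For $S\subset[n]$ and an extension $K$ of $\F$, view $f$ as a polynomial in the variables outside $S$, and let $V_S\subset K[x_S]$ be the $K$-span of its coefficients. Thus $V_{[n]}=Kf$ and $V_\varnothing=K$. We use \eqref{eq:roabp} only through the following standard fact (see \cite{Nis91}).

\begin{lemma}\label{lem:coef}
Under Assumption \ref{ass:roabp}, $\dim V_S\le s^2$ for every interval $S\subset[n]$. Moreover, $V_{S\cup S'}\subset V_SV_{S'}$ whenever $S$ and $S'$ are disjoint.
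\end{lemma}

A proof is given in Appendix \ref{app}.

\subsection{Input design}

\begin{definition}[Template]
A \emph{template} in dimension $N$ is a vector $v^*\in\F[t]^N$, where $t$ is a finite tuple of variables, whose $N$ coordinates are linearly independent over $\F$.
\end{definition}

The simplest example is the curve $v^*(t)=(1,t,\dots,t^{N-1})$. Given a template and an integer $q$, the \emph{templated input} is the polynomial map
\begin{equation}\label{eq:G}
G_q=\mu_1v^*(t_1)+\dots+\mu_qv^*(t_q),
\end{equation}
where the amplitudes $\mu_i$ and the tuples $t_i$ consist of independent variables.

In control terms, $F(G_q)$ is the output $f(\xi_q)$ of the integrator $\xi_i=\xi_{i-1}+\mu_iAv^*(t_i)$ started at $\xi_0=b$. On each period the template is applied with a new amplitude, through an unknown actuator matrix $A$. Under Assumption \ref{ass:rank}, $Av^*$ is again a template. Hence a result that holds for all templates when $A$ is the identity holds for every $A$.

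\subsection{Main results}

\begin{theorem}[Universality theorem]\label{th:univ}
There is an absolute constant $C$ with the following property. Let $F$ be as in \eqref{eq:F}, and let Assumptions \ref{ass:roabp} and \ref{ass:rank} hold. Then, for every template $v^*$ in dimension $N$ and every integer $q\ge C\log^8s$, the polynomial $F(G_q)$ is nonzero.
\end{theorem}

Sections \ref{sec:red} and \ref{sec:univ} contain the proof. Evaluating \eqref{eq:G} on a grid gives the announced test.

\begin{theorem}[Identity testing theorem]\label{th:pit}
Let $q=\lceil C\log^8s\rceil$, and let $\Omega$ be any set of $Ns+1$ elements of $\F$ or of an extension of $\F$. Then
\[
\mathcal H=\Big\{\sum_{i=1}^q\mu_i\,(1,t_i,\dots,t_i^{N-1})\;:\;\mu_i,t_i\in\Omega\Big\}
\]
is a hitting set for the polynomials \eqref{eq:F} satisfying Assumptions \ref{ass:roabp} and \ref{ass:rank}. It has $(Ns)^{O(\log^8s)}$ points, each computable with $O(qN)$ field operations.
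\end{theorem}

For example, an entry of a product of $d$ generic $m\times m$ matrices has an ROABP of width $2m$: read the variables one at a time, keeping the current row vector and the partial sums of the next one. So Theorem \ref{th:pit} gives a quasi-polynomial hitting set for the orbit of iterated matrix multiplication, for all $m$ and $d$.

The freedom to choose the template also gives lower bounds that hold in every frame.

\begin{corollary}\label{cor:det}
If the $m\times m$ determinant has the form \eqref{eq:F}, with $A$ of rank $n$ and $f$ an ROABP of width $w$, then $w\ge2^{\Omega(m^{1/8})}$.
\end{corollary}

\begin{remark}
Assumption \ref{ass:rank} cannot be removed from Theorem \ref{th:univ}, even if $F\neq0$ is required. Indeed, the determinant has a branching program of polynomial size, and it vanishes on all sums of $m-1$ matrices of rank one. Since it also has an ROABP of width $2^m$, the number $q$ must grow at least like $\log s$.
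\end{remark}

\section{Reduction theorem}\label{sec:red}

In this section we fix a template $v^*$ in dimension $n\le s$. We first describe how a sample of the template simplifies a space of polynomials. We then show that polylogarithmically many samples reduce a quasi-polynomial bound on the dimension of its hull to the square root of that bound.

\subsection{Generic samples and leading spaces}

From now on, $K=\F(\mu_i,t_i:i\ge1)$ is the field of rational functions in infinitely many independent amplitudes and tuples. Set
\[
v_i=\mu_iv^*(t_i)\in K^n .
\]
Let $P\subset K[x]$ be the space of polynomials of total degree at most $s$. Let $\TT\subset\mathrm{End}_K(P)$ be the span of the translations $\tau_a$, $a\in K^n$. It is a commutative algebra of finite dimension, and $\hull V=\TT V$ for $V\subset P$.

\begin{lemma}\label{lem:gen}
For every set $E$ of $ns$ positive integers, the operators $\tau_{v_i}$, $i\in E$, generate the $K$-algebra $\TT$.
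\end{lemma}

This lemma, proved in Appendix \ref{app}, is the only place where we use the independence of the coordinates of $v^*$.

A permutation $\pi$ of the positive integers defines an automorphism of $K$, which sends $(\mu_i,t_i)$ to $(\mu_{\pi(i)},t_{\pi(i)})$. It acts on $P$ through the coefficients, and on $\TT$ by conjugation, so that $\pi\tau_{v_i}\pi^{-1}=\tau_{v_{\pi(i)}}$. These actions are semilinear bijections. They preserve dimensions, sums and products of subspaces. We call $V\subset P$ \emph{$m$-symmetric} if $\pi V=V$ for every $\pi$ fixing $1,\dots,m$.

Let $z$ be a new variable. A nonzero $g\in K(z)[x]$ can be written as $g_1/g_2$, with $g_1\in K[x][z]$ and $g_2\in K[z]$ monic. We write $\lc(g)\in K[x]$ for the coefficient of the highest power of $z$ in $g_1$. It does not depend on the representation, and $\lc$ is multiplicative.

\begin{definition}[Leading space]
Let $V\subset K[x]$ have finite dimension and let $v\in K^n$. Let $V[v]$ be the $K(z)$-span of the polynomials $g(x+zv)$, $g\in V$. The \emph{leading space} of $V$ along $v$ is
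\[
V^v=\{\lc(g)\;:\;g\in V[v],\ g\ne0\}\cup\{0\}.
\]
For a tuple of indices $I=(i_1,\dots,i_j)$, we write $V^I=(\cdots(V^{v_{i_1}})\cdots)^{v_{i_j}}$.
\end{definition}

Thus $V^v$ is the limit of the translates $\tau_{zv}V$ as the amplitude $z$ tends to infinity.

\begin{lemma}\label{lem:lead}
Leading spaces have the following properties.
\begin{enumerate}[(i)]
\item $V^v$ is a subspace of $\hull V$, and $\dim V^v=\dim V$.
\item $V^v$ is stable under $\tau_v$, and under every translation under which $V$ is stable.
\item If $V\subset K[x_S]$, then $V^v\subset K[x_S]$. If $V\subset V_1V_2$, where $V_1$ and $V_2$ involve disjoint sets of variables, then $V^v\subset V_1^vV_2^v$.
\item If $V=Kg$ and some element of $V^v$ is nonzero at $a\in K^n$, then $g(a+\zeta v)\ne0$ for some $\zeta\in K$.
\item $\pi(V^I)=(\pi V)^{\pi I}$ for every permutation $\pi$. In particular, if $V$ is $m$-symmetric, then $V^{v_{m+1}}$ is $(m+1)$-symmetric.
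\end{enumerate}
\end{lemma}

The proof is in Appendix \ref{app}. We now fix the parameters
\begin{equation}\label{eq:param}
\sigma=\lceil\log s\rceil,\qquad k=30\sigma,\qquad J=5\sigma k,\qquad T=2J^3+J^2 .
\end{equation}
Since $\sigma\le2^{\sigma-1}$, we have $T+1\le4J^3<2^{24}\sigma^6\le2^{24\sigma}$. Therefore
\begin{equation}\label{eq:room}
(T+1)\,s^4<2^k .
\end{equation}

\begin{theorem}[Reduction theorem]\label{th:red}
Let $V\subset P$ be $m$-symmetric, with $\dim V\le s^2$ and $\dim\hull V<2^{2J^2}$. Then
\[
\dim\hull{V^{(m+1,\dots,m+kT)}}<2^{J^2}.
\]
\end{theorem}

The space $V$ and the integer $m$ are fixed until the end of the section. Let us outline the argument. A leading space along $k$ samples is small and stable under $k$ translations, so these satisfy a multilinear relation on it. We collect the relations that would arise from all the samples not yet used into a space of operators $\ann$. We then show that a power $\ann^L$ eventually kills the hull, and lower $L$ one unit at a time. The exponent $L$ serves as a degree, adapted to $V$.

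\subsection{Annihilating operators}

A \emph{block} is a tuple of $k$ distinct positive integers. For $0\le\ell\le T$, a block or an index is \emph{fresh at time $\ell$} if it involves only integers larger than $m+k\ell$. The block used at time $\ell$ is $I_\ell=(m+k\ell+1,\dots,m+k\ell+k)$. Set
\[
V_0=V,\qquad V_{\ell+1}=V_\ell^{I_\ell},\qquad M_\ell=\hull{V_\ell}.
\]
By Lemma \ref{lem:lead}, $V_\ell$ is $(m+k\ell)$-symmetric, $\dim V_\ell\le s^2$, and $M_{\ell+1}\subset M_\ell$. We have to bound $\dim M_T$.

For a block $I=(i_1,\dots,i_k)$ and $\rho\in K[y_1,\dots,y_k]$, write $\rho(\tau_I)=\rho(\tau_{v_{i_1}},\dots,\tau_{v_{i_k}})$. If $I$ is fresh at time $\ell$, define the subspace of $\TT$
\[
\ann_\ell(I)=\big\{\rho(\tau_I)\;:\;\rho\text{ is multilinear and }\rho(\tau_I)\text{ vanishes on }V_0^I,V_1^I,\dots,V_\ell^I\big\}.
\]
Here multilinear means of degree at most one in each variable. Let $\ann_\ell$ be the sum of the spaces $\ann_\ell(I)$ over all blocks $I$ fresh at time $\ell$.

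\begin{lemma}\label{lem:ann}
Let $0\le\ell\le T$.
\begin{enumerate}[(i)]
\item For each block $I$ fresh at time $\ell$, there is a nonzero multilinear $\rho$ with $\rho(\tau_I)\in\ann_\ell(I)$.
\item If $\ell<T$, then $\ann_\ell(I_\ell)M_{\ell+1}=0$. Moreover $\ann_{\ell+1}(I)\subset\ann_\ell(I)$ for $I$ fresh at time $\ell+1$, and $\ann_{\ell+1}\subset\ann_\ell$.
\item A permutation $\pi$ fixing $1,\dots,m+k\ell$ preserves $M_\ell$ and $\ann_\ell$, and maps $\ann_\ell(I)$ onto $\ann_\ell(\pi I)$.
\item For every finite set $E$ of indices, $\ann_\ell$ is the sum of the $\ann_\ell(I)$ over the blocks $I$ that are fresh at time $\ell$ and disjoint from $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Lemma \ref{lem:lead}, each of $V_0^I,\dots,V_\ell^I$ has dimension at most $s^2$ and is stable under $\tau_{v_i}$ for all $i\in I$. So the vanishing of $\rho(\tau_I)$ on all of them amounts to at most $(T+1)s^4$ homogeneous linear conditions on the $2^k$ coefficients of $\rho$. By \eqref{eq:room}, there is a nonzero solution.

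(ii) The space $\ann_\ell(I_\ell)$ kills $V_{\ell+1}$. It also kills $\TT V_{\ell+1}$, because $\TT$ is commutative. The two inclusions follow from the definitions.

(iii) Such a permutation preserves $V_0,\dots,V_\ell$ and permutes the fresh blocks. The claim follows from Lemma \ref{lem:lead}(v).

(iv) Since $\TT$ has finite dimension, $\ann_\ell=\ann_\ell(H_1)+\dots+\ann_\ell(H_c)$ for finitely many fresh blocks $H_j$. Choose $\pi$ fixing $1,\dots,m+k\ell$ and moving all these blocks outside $E$, and apply (iii) to this equality.
\end{proof}

\begin{lemma}[Dimension lemma]\label{lem:dim}
Let $0\le\ell\le T$ and $L\ge1$. Let $Z\subset M_\ell$ be a subspace that is stable under $\TT$ and contains $\ann_\ell^LM_\ell$. Then $\dim M_\ell/Z<2^{JL}$.
\end{lemma}

\begin{proof}
Choose a set $E$ of $ns$ indices fresh at time $\ell$. By Lemma \ref{lem:gen}, the morphism $K[y_i:i\in E]\to\TT$ given by $y_i\mapsto\tau_{v_i}$ is onto. Let $\II$ be the ideal of polynomials that act as zero on $M_\ell/Z$. As $M_\ell=\TT V_\ell$, the dimension of $M_\ell/Z$ is at most $s^2$ times the number of standard monomials of $\II$.

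The operator $\tau_{v_i}-1$ lowers the degree, so $(y_i-1)^{s+1}\in\II$. Hence all exponents in a standard monomial are at most $s$.

Next, consider a monomial whose support has at least $kL$ elements. Pick $L$ disjoint blocks in this support. For each of them, take a polynomial given by Lemma \ref{lem:ann}(i), written in the variables of that block. The product of these polynomials is nonzero and multilinear, and it lies in $\II$. Its leading monomial divides the given monomial, which is therefore not standard.

There are thus at most $(1+ns^2)^{kL}\le2^{4\sigma kL}$ standard monomials. It follows that
\[
\dim M_\ell/Z\le2^{2\sigma+4\sigma kL}<2^{5\sigma kL}=2^{JL}.\qedhere
\]
\end{proof}

\subsection{Exchange of samples}

For a subspace $\mathfrak b\subset\TT$, we write $\ker_\ell\mathfrak b=\{g\in M_\ell:\mathfrak bg=0\}$. The next lemma is the main step. The time that it requires depends on the codimension of a kernel, and not on the dimension of the hull.

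\begin{lemma}[Exchange lemma]\label{lem:exch}
Let $1\le h\le L$ and $0\le\ell\le T-h$. If $\ker_\ell\ann_\ell^L$ has codimension less than $2^h$ in $M_\ell$, then $\ann_{\ell+h}^LM_{\ell+h}=0$.
\end{lemma}

\begin{proof}
For $0\le r\le T$ and $0\le j\le L$, choose pairwise disjoint blocks $H_1,\dots,H_j$ fresh at time $r$, and set
\[
e(r,j)=\dim M_r-\dim\ker_r\big(\ann_r(H_1)\cdots\ann_r(H_j)\,\ann_r^{L-j}\big).
\]
Any two choices of blocks differ by a permutation fixing $1,\dots,m+kr$. By Lemma \ref{lem:ann}(iii), $e(r,j)$ does not depend on the choice. Shrinking the space of operators, or the space on which they act, cannot increase the codimension of the common kernel. Hence $e(r,j)$ is nonincreasing in $j$, and by Lemma \ref{lem:ann}(ii) it is nonincreasing in $r$.

We claim that, for $r<T$ and $j<L$,
\begin{equation}\label{eq:pascal}
e(r+1,j)+e(r,j+1)\le e(r,j).
\end{equation}
Take $H_1,\dots,H_j$ fresh at time $r+1$, so that they are disjoint from $I_r$. Set
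\[
\mathfrak b=\ann_r(H_1)\cdots\ann_r(H_j)\,\ann_r^{L-j-1},\qquad
Z=\ker_r(\mathfrak b\,\ann_r),\qquad Z'=\ker_r\big(\mathfrak b\,\ann_r(I_r)\big).
\]
Then $Z\subset Z'$, and $Z$ has codimension $e(r,j)$ in $M_r$. The block $I_r$ is itself fresh at time $r$, so it may serve as $H_{j+1}$. Hence $Z'$ has codimension $e(r,j+1)$. By Lemma \ref{lem:ann}(ii), $M_{r+1}\subset Z'$, and the kernel that defines $e(r+1,j)$ contains $M_{r+1}\cap Z$. Therefore
\[
e(r+1,j)\le\dim\frac{M_{r+1}}{M_{r+1}\cap Z}\le\dim\frac{Z'}{Z}=e(r,j)-e(r,j+1),
\]
which is \eqref{eq:pascal}.

Both terms on the left of \eqref{eq:pascal} are at least $e(r+1,j+1)$. So $e(r+1,j+1)\le e(r,j)/2$. Starting from $e(\ell,0)<2^h$, we obtain $e(\ell+h,h)=0$.

It remains to see that $e(r,j+1)=0$ implies $e(r,j)=0$, for $r\le T$ and $j<L$. Take disjoint blocks $H_1,\dots,H_j$ fresh at time $r$, and define $\mathfrak b$ as above. If $e(r,j+1)=0$, then $\mathfrak b\,\ann_r(I)M_r=0$ for every fresh block $I$ disjoint from them. Summing over $I$ and using Lemma \ref{lem:ann}(iv) gives $\mathfrak b\,\ann_rM_r=0$, that is, $e(r,j)=0$. Applying this $h$ times yields $e(\ell+h,0)=0$, as required.
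\end{proof}

The two lemmas can now be applied in alternation.

\begin{proof}[Proof of Theorem \ref{th:red}]
Since $\dim M_0<2^{2J^2}$, Lemma \ref{lem:exch} applies with $\ell=0$ and $h=L=2J^2$. Thus $\ann_\ell^{2J^2}M_\ell=0$ at time $\ell=2J^2$.

Suppose now that $\ann_\ell^{L+1}M_\ell=0$ for some $L\ge J$ and $\ell\le T-J$. The space $Z=\ker_\ell\ann_\ell^L$ is stable under $\TT$ and contains $\ann_\ell M_\ell$. By Lemma \ref{lem:dim} with exponent one, its codimension is less than $2^J$. Lemma \ref{lem:exch} with $h=J$ then gives $\ann_{\ell+J}^LM_{\ell+J}=0$.

So the exponent drops by one every $J$ time steps, until it reaches $J$. This happens at time $2J^2+J(2J^2-J)=T$. Hence $\ann_T^JM_T=0$, and Lemma \ref{lem:dim} with $Z=0$ gives $\dim M_T<2^{J^2}$.
\end{proof}

\section{Universality theorem}\label{sec:univ}

We keep the template $v^*$ in dimension $n$, the field $K$ and the parameters \eqref{eq:param}. Let $f$ satisfy Assumption \ref{ass:roabp}. For $S\subset[n]$, write $V_{S,m}=(V_S)^{(1,\dots,m)}$. We first apply the reduction theorem along a dyadic decomposition of $[n]$. The same samples serve all intervals of a given level.

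\begin{proposition}\label{prop:hull}
The space $V_{[n],\sigma kT}$ is a line, and its hull has dimension less than $2^{J^2}$.
\end{proposition}

\begin{proof}
The first claim follows from $V_{[n]}=Kf$ and Lemma \ref{lem:lead}(i). Call the sets $\{a2^h+1,\dots,(a+1)2^h\}\cap[n]$, for integers $a\ge0$, the intervals of level $h$. We prove by induction that
\begin{equation}\label{eq:ind}
\dim\hull{V_{S,hkT}}<2^{J^2}\qquad\text{for every interval $S$ of level $h$}.
\end{equation}
At level $0$, the hull consists of univariate polynomials of degree at most $s$. Its dimension is at most $s+1<2^{J^2}$.

Assume \eqref{eq:ind}, and set $m=hkT$. An interval $S$ of level $h+1$ is the disjoint union of two intervals $S_1,S_2$ of level $h$, possibly empty. Lemmas \ref{lem:coef} and \ref{lem:lead}(iii) give $V_{S,m}\subset V_{S_1,m}V_{S_2,m}$. Translations respect products, so
\[
\dim\hull{V_{S,m}}\le\dim\hull{V_{S_1,m}}\cdot\dim\hull{V_{S_2,m}}<2^{2J^2}.
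\]
The space $V_S\subset P$ is spanned by polynomials over $\F$, so it is $0$-symmetric. By the same two lemmas, $V_{S,m}$ is $m$-symmetric and has dimension at most $s^2$. Theorem \ref{th:red} now gives \eqref{eq:ind} at level $h+1$. Finally, $[n]$ is an interval of level $\sigma$.
\end{proof}

A polynomial with a small hull is detected by few samples. The following is the known small-support argument for polynomials with few partial derivatives \cite{FS13b,FGS18}, stated for translations.

\begin{lemma}\label{lem:final}
Let $g\in P$ be nonzero, with $\dim\hull{Kg}<2^h$. Then $g$ is nonzero at some linear combination of fewer than $h$ of the vectors $v_i$.
\end{lemma}

\begin{proof}
Let $K[y_1,\dots,y_{ns}]$ act on $P$ by $y_i\mapsto\tau_{v_i}$, and let $\II$ be the annihilator of $g$. By Lemma \ref{lem:gen}, the polynomials $y^eg$, with $y^e$ standard for $\II$, form a basis of $\hull{Kg}$. Since $K$ is infinite, some translate of $g$ is nonzero at the origin. Hence there is a standard $y^e$ with
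\[
(y^eg)(0)=g\Big(\sum_ie_iv_i\Big)\ne0 .
\]
If its support has $j$ elements, then $y^e$ has at least $2^j$ divisors, all of them standard. Thus $j<h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:univ}]
The polynomial $f(x+b)$ satisfies Assumption \ref{ass:roabp}. By Assumption \ref{ass:rank}, $Av^*$ is a template in dimension $n$. So we may suppose that $N=n$ and $F=f$.

Let $m=\sigma kT$, and let $g$ span $V_{[n],m}$. By Proposition \ref{prop:hull} and Lemma \ref{lem:final}, $g(a)\ne0$ for a combination $a$ of fewer than $J^2$ vectors $v_i$. Apply Lemma \ref{lem:lead}(iv) successively to $v_m,v_{m-1},\dots,v_1$. We obtain $\zeta_1,\dots,\zeta_m\in K$ such that
\[
f(a+\zeta_1v_1+\dots+\zeta_mv_m)\ne0 .
\]
For $q\ge m+J^2$, this point is a value of the polynomial map $G_q$ at arguments in $K$. Therefore $f(G_q)$ is not the zero polynomial. By \eqref{eq:param}, $m+J^2=O(\sigma^8)$ with an absolute constant.
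\end{proof}

\begin{proof}[Proof of Theorem \ref{th:pit}]
Take $v^*(t)=(1,t,\dots,t^{N-1})$. By Theorem \ref{th:univ}, $F(G_q)$ is a nonzero polynomial in $2q$ variables. Its degree in each variable is at most $Ns$, so it does not vanish on all of $\Omega^{2q}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:det}]
Let $m\ge2$. Since $A$ is onto, $f$ has degree $m$ and $n\le m^2$. So Assumption \ref{ass:roabp} holds with $s=\max(m^2,w)$. The entries of a generic matrix of rank one are distinct monomials, hence they form a template. For this template, $\det(G_{m-1})=0$. Theorem \ref{th:univ} forces $m-1<C\log^8s$. For large $m$, this implies $s>m^2$, and so $w=s\ge2^{\Omega(m^{1/8})}$.
\end{proof}

\section{Conclusion and perspective}

We have shown that a nonzero ROABP of polynomial size cannot vanish on all sums of polylogarithmically many rescaled samples of a template. Since linear changes of frame preserve templates, this gives quasi-polynomial hitting sets for the orbits of all such programs, over any field.

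We have not optimized the exponent $8$, and for very small width the bounds of \cite{ST21,BG22} remain better. It would be interesting to know whether $O(\log s)$ samples suffice. This would match the size $s^{O(\log s)}$ of \cite{AGKS15}, where the frame is known. Our method does not give a hitting set for the orbit of the determinant, as Corollary \ref{cor:det} shows. Nor does it treat the sum of two programs that are read-once in different frames, since Lemma \ref{lem:lead}(iii) requires disjoint sets of variables.

\appendix

\section{Proofs of Lemmas \ref{lem:coef}, \ref{lem:gen} and \ref{lem:lead}}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:coef}]
Let $S$ be an interval. By \eqref{eq:roabp}, $f$ is a combination of the $w^2$ entries of $\prod_{i\in S}B_i(x_i)$, with coefficients that involve only variables outside $S$. So $V_S$ lies in the span of these entries.

Let $g\in V_{S\cup S'}$. Its coefficients with respect to $x_{S'}$ lie in $V_S$, and its coefficients with respect to $x_S$ lie in $V_{S'}$. Hence $g$ belongs to $(V_S\otimes K[x_{S'}])\cap(K[x_S]\otimes V_{S'})=V_S\otimes V_{S'}$.
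\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:gen}]
For $R\subset E$, set $v_R=\sum_{i\in R}v_i$. We first show that the evaluations at the points $v_R$ span the dual of $P$. The matrix of values of the monomials of degree at most $s$ at these points has entries in $\F[\mu_i,t_i:i\in E]$. It suffices to find one specialization, over the algebraic closure $\overline\F$, at which it has rank $\dim P$.

The coordinates of $v^*$ remain independent over $\overline\F$, so its image lies in no linear hyperplane. Choose $\theta_1,\dots,\theta_n$ such that the vectors $v^*(\theta_j)$ form a basis of $\overline\F^n$. Choose distinct elements $c_0=0,c_1,\dots,c_s$ of $\overline\F$. Identify $E$ with $[n]\times[s]$, and specialize the sample of index $(j,l)$ to $(c_l-c_{l-1})v^*(\theta_j)$. In the chosen basis, the subset sums contain the grid $\{c_0,\dots,c_s\}^n$. No nonzero polynomial of degree at most $s$ vanishes on this grid, which gives the required rank.

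Consequently, for each $a\in K^n$ there are $\kappa_R\in K$ such that $g(a)=\sum_R\kappa_Rg(v_R)$ for all $g\in P$. Applying this identity to all translates of $g$ gives $\tau_a=\sum_R\kappa_R\prod_{i\in R}\tau_{v_i}$ on $P$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:lead}]
(i) Set $W=\hull V$, which has finite dimension. Since $K$ is infinite, interpolation in $z$ shows that the coefficients of $g(x+zv)$ lie in $W$ for every $g\in V$. So $V[v]\subset W\otimes K(z)$. The substitution $x\mapsto x+zv$ is invertible, so $V[v]$ has dimension $\dim V$ over $K(z)$.

Let $\OO\subset K(z)$ be the ring of functions with no pole at infinity. It is a principal ideal domain. Set $\Lambda=V[v]\cap(W\otimes\OO)$. The quotient $(W\otimes\OO)/\Lambda$ is torsion-free, hence free. So $\Lambda$ is a direct summand of rank $\dim V$, and its image under evaluation at infinity is a subspace of $W$ of dimension $\dim V$. Every nonzero value at infinity is a leading coefficient. Conversely, a nonzero $g\in V[v]$, multiplied by a suitable power of $z$, lies in $\Lambda$ and has value $\lc(g)$. So this image is $V^v$.

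(ii) If $g(x,z)\in V[v]$, then $g(x+v,z-1)\in V[v]$, because this substitution fixes the generators of $V[v]$. Its leading coefficient is $\tau_v\lc(g)$. If $V$ is stable under $\tau_a$, then $g(x+a,z)\in V[v]$, with leading coefficient $\tau_a\lc(g)$.

(iii) The first claim follows from (i). For the second, the definition gives $V^v\subset(V_1V_2)^v$, and multiplicativity of $\lc$ gives $V_1^vV_2^v\subset(V_1V_2)^v$. Since the sets of variables are disjoint, both sides of the last inclusion have dimension $\dim V_1\cdot\dim V_2$ by (i). They are therefore equal.

(iv) The space $V^v$ is spanned by the top coefficient of $g(x+zv)$. If this coefficient is nonzero at $a$, then $g(a+zv)$ is a nonzero polynomial in $z$. It takes a nonzero value because $K$ is infinite.

(v) Extend $\pi$ to $K(z)$ by fixing $z$. It maps $V[v]$ onto $(\pi V)[\pi v]$ and commutes with $\lc$. The claim follows by iteration.
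\end{proof}

\end{document}
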